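\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\SMod}{SMod}
\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\vcd}{vcd}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\SI}{\mathcal{SI}}
\newcommand{\p}[1]{\smallskip\noindent{\bf #1}}

\begin{document}

\title{Normal subgroups of finite type in mapping class groups}
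\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a normal subgroup of type $\FP_\infty$ in the mapping class group of a closed surface of genus $g\geq 2$ is either finite or of finite index. Thus the lack of a finite classifying space, previously established one group at a time for the Torelli group and its relatives, is shared by every infinite normal subgroup of infinite index. We prove the same statement for the hyperelliptic mapping class group, over an arbitrary field, and use it to treat the full group by Smith theory. As an application of the method, we obtain the corresponding theorem for $\Out(F_n)$.
\end{abstract}

\maketitle

\section{Introduction}

Write $\Mod(S_g)$ for the mapping class group of a closed orientable surface $S_g$ of genus $g\geq 2$. Fix a hyperelliptic involution $s$, and write $\SMod(S_g)$ for its centralizer. The kernels of the actions of these two groups on $H_1(S_g;\Z)$ are the Torelli group $\mathcal I(S_g)$ and the hyperelliptic Torelli group $\SI(S_g)$. Both kernels are known to have infinitely generated homology. This paper shows that the resulting failure of finiteness has nothing to do with the particular representation.

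\p{Normal subgroups of finite type.} A group is \emph{of type $\FP_n$} over a ring $R$ if the trivial module $R$ has a projective resolution over the group ring that is finitely generated in degrees at most $n$. If no ring is named, then $R=\Z$. The group $\Mod(S_g)$ is of type $\FP_\infty$, as are its finite subgroups and its subgroups of finite index. For a surface with a marked point, the point-pushing subgroup is a further normal subgroup of this type. For closed surfaces there are no further examples.

\begin{maintheorem}\label{thm:mod}
For $g\geq 2$, every normal subgroup of $\Mod(S_g)$ of type $\FP_{4g-5}$ is finite or has finite index.
\end{maintheorem}

\begin{maintheorem}\label{thm:smod}
For $g\geq 2$, every normal subgroup of $\SMod(S_g)$ that is of type $\FP_{2g-1}$ over some field is finite or has finite index.
\end{maintheorem}

The numbers $4g-5$ and $2g-1$ are the virtual cohomological dimensions of the two groups. We will use throughout that a group of type $\FP_d$ with virtual cohomological dimension at most $d$ is of type $\FP_\infty$. The same fact gives the following consequence.

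\begin{cor}\label{cor}
Let $N$ be an infinite normal subgroup of infinite index in $\Mod(S_g)$ or $\SMod(S_g)$, and let $d=\vcd(N)$. Then $N$ is not of type $\FP_d$. In particular, $N$ has no classifying space with finite $d$-skeleton.
\end{cor}

This applies, for instance, to any infinite kernel of a representation with infinite image, in any dimension and over any ring.

\p{Earlier work.} Mess proved that $\mathcal I(S_2)$ is free of infinite rank \cite{mess}, and Akita proved that the total rational homology of $\mathcal I(S_g)$ is infinite dimensional for $g\geq 7$ \cite{akita}. Bestvina--Bux--Margalit showed that $\cd\mathcal I(S_g)=3g-5$, with infinitely generated homology in that degree \cite{bbm}. Brendle--Childers--Margalit, whose paper is our starting point, did the same for $\SI(S_g)$, where the dimension is $g-1$ \cite{bcm}. Gaifullin treated the degrees from $2g-3$ to $3g-6$ for $\mathcal I(S_g)$, and the top degree for the Johnson kernel \cite{g1,g2}. Spiridonov has recently studied $H_2(\SI(S_3))$ \cite{spir}. These arguments depend on the action on $H_1(S_g;\Z)$, and we know of no earlier result of this kind for arbitrary normal subgroups.

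Combined with \cite{bcm}, Corollary~\ref{cor} shows that no nontrivial normal subgroup of $\SMod(S_g)$ contained in $\SI(S_g)$ is of type $\FP_{g-1}$. For $g=3$, none of them is finitely presentable.

Weak finiteness properties do not suffice for our theorems. The Torelli group is finitely generated for $g\geq 3$ \cite{johnson}. Gaifullin has shown that its homology is finitely generated in degrees at most $g-2$ \cite{g3}, and in degree $2$ when $g=3$ \cite{g4}. Our methods do not locate the first degree in which finiteness fails, and they do not show that the failure is visible with trivial coefficients. In these respects the results above say more about the groups that they cover.

\p{Subgroups without twists.} Under one extra hypothesis we can pass to subgroups of finite index, that is, to finite covers of moduli space.

\begin{theorem}\label{thm:notwist}
Let $g\geq 3$, and let $G$ have finite index in $\Mod(S_g)$. Let $N$ be a normal subgroup of $G$ of type $\FP_\infty$ over $\Q$. If $N$ contains no nontrivial power of a Dehn twist, then $N$ is finite.
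\end{theorem}

\p{Free groups.} Bestvina--Bux--Margalit also proved that the Torelli subgroup of $\Out(F_n)$ has infinitely generated top homology \cite{bbm2}. Here too there is a general statement.

\begin{theorem}\label{thm:out}
For $n\geq 3$, every normal subgroup of $\Out(F_n)$ of type $\FP_\infty$ over $\Q$ is finite or has finite index.
\end{theorem}

Our basic tool is that dimensions add in an extension whose kernel has finite type. This goes back to Fel'dman; see \cite[Section 5]{bieri}. We play it against product subgroups of full dimension. The argument is in the spirit of work on subgroups of direct products \cite{bhms} and of Bridson's use of commuting subsurface groups \cite{bridson}. It proves Main Theorem~\ref{thm:smod}, but $\Mod(S_g)$ has too few such subgroups. Theorem~\ref{thm:notwist} uses a second idea, modeled on the fact that a finite fiber of a Poincar\'e complex is a Poincar\'e complex \cite{gottlieb}. Smith theory for the involution $s$, in the form developed by Brown \cite{brown}, joins the two.

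\section{Dimensions of quotients}\label{sec:dim}

Fix a field $k$. All groups are countable, and cohomological dimension $\cd$, homological dimension $\hd$, and projective dimension $\pd$ are taken over $k$. Recall that $\cd H$ is the global dimension of $kH$, that $\hd$ is additive on direct products and subadditive on extensions, and that $\hd\leq\cd$, with equality for groups of type $\FP_\infty$.

Our quotient groups may have infinite dimension, so we measure them by the \emph{finitistic dimension}
\[
\delta(H)=\sup\{\pd W : W \text{ is a $kH$-module with } \pd W<\infty\}.
\]

\begin{lemma}\label{lem:delta}
Let $H$, $H_1$, and $H_2$ be groups.
\begin{enumerate}
\item If $H_1\leq H$, then $\delta(H_1)\leq\delta(H)$.
\item If $H$ is infinite and finitely generated, then $\delta(H)\geq1$.
\item Let $Z\leq H$ be central of finite rank $r$. If $Z\cong\Z^r$ or $k=\Q$, then $\delta(H)\geq r+\delta(H/Z)$.
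\item If some $kH_2$-module $W_2$ of finite projective dimension has $H_j(H_2;W_2)\neq0$, then $\delta(H_1\times H_2)\geq\delta(H_1)+j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Induction preserves projective dimension.

(2) If $h_1,\dots,h_l$ generate $H$, then the map $kH\to(kH)^l$ given by $x\mapsto(x(h_i-1))_i$ is injective. Its cokernel $W$ has $\pd W\leq1$ and $\Ext^1(W,k)=k$.

(3) In both cases $\cd Z<\infty$. For $M$ with trivial $Z$-action, $H^q(Z;M)$ is $M$ when $q=r$ and vanishes when $q>r$. Let $W$ be a $k[H/Z]$-module with $\pd W=m<\infty$, and choose $M$ with $\Ext^m_{H/Z}(W,M)\neq0$. Over $H$ the module $W$ has projective dimension at most $m+\cd Z$. The Hochschild--Serre spectral sequence gives $\Ext_H^{m+r}(W,M)\cong\Ext^m_{H/Z}(W,M)\neq0$.

(4) Let $W_1$ be a $kH_1$-module with $\pd W_1=m<\infty$, and choose $M$ with $\Ext^m(W_1,M)\neq0$. Then $W_1\otimes W_2$ has finite projective dimension. Let $H_2$ act trivially on $M$. By the K\"unneth formula, $\Ext^{m+j}(W_1\otimes W_2,M)$ contains $\Hom_k(H_j(H_2;W_2),\Ext^m(W_1,M))\neq 0$.
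\end{proof}

For the rest of this section, $G$ is a finitely generated group with $\nu=\cd G<\infty$, and $N$ is a normal subgroup of type $\FP_\infty$ over $k$. We set
\[
Q=G/N,\qquad a=\cd N,\qquad b=\nu-a.
\]
A bar denotes the image in $Q$. We reuse this notation in later sections.

\begin{prop}\label{prop:add}
We have $\delta(Q)\leq b$. In particular, if $b=0$ then $Q$ is finite.
\end{prop}

\begin{proof}
Since $N$ is of type $\FP_\infty$, the group $H^a(N;kN)$ is nonzero and $H^a(N;kG)$ is a direct sum of copies of it, indexed by the cosets of $N$. The group $Q$ permutes these copies simply transitively, so $H^a(N;kG)$ is a nonzero free $kQ$-module.

Let $W$ be a $kQ$-module with $\pd W=m<\infty$. Then $\Ext^m_Q(W,\cdot)$ is nonzero on some free module, and hence on $H^a(N;M)$ for some free $kG$-module $M$. This is the corner term of the spectral sequence
\[
\Ext^p_Q(W,H^q(N;M))\Longrightarrow\Ext_G^{p+q}(W,M).
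\]
Therefore $m+a\leq\nu$. The last statement follows from Lemma~\ref{lem:delta}(2).
\end{proof}

\begin{prop}\label{prop:dich}
If $\Z^\nu\cong A\leq G$, then $\bar A$ has rank $b$. If $F\times A\leq G$, where $F$ is free of rank two and $A\cong\Z^{\nu-1}$, then one of the following holds:
\begin{enumerate}
\item $\bar A$ has rank $b-1$, and $N\cap F=1$;
\item $\bar A$ has rank $b$ and has finite index in $\bar F\bar A$, and $N\cap F\neq1$.
\end{enumerate}
\end{prop}

\begin{proof}
For $A\cong\Z^\nu$, the rank of $\bar A$ is at most $\delta(Q)\leq b$, and the rank of $N\cap A$ is at most $a$. These ranks sum to $\nu$, which proves the first statement.

Now consider $F\times A$. Adjoining an element of $F$ to $A$ shows that $\bar A$ has rank $b-1$ or $b$. In the first case $N\cap A$ has rank $a$. As $N$ does not contain $\Z^{a+1}$, we have $N\cap F=1$.

In the second case, choose $Z\cong\Z^b$ in $\bar A$. It is central in $\bar F\bar A$. If it had infinite index, Lemma~\ref{lem:delta} would give $\delta(Q)\geq b+1$. So it has finite index. Then $\bar F$ is virtually abelian, and so $N\cap F\neq1$.
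\end{proof}

The next lemma is our source of modules of finite projective dimension.

\begin{lemma}\label{lem:trunc}
Let $K\trianglelefteq L\leq G$, and let $V$ be a $kL$-module with $H_j(K;V)=0$ for $j>m$, where $m\geq0$. There is a $k[L/K]$-module $W$ of finite projective dimension that contains $H_m(K;V)$ and satisfies
\[
H_j(L/K;W)\cong H_{m+j}(L;V)\qquad(j\geq1).
\]
\end{lemma}

\begin{proof}
Take the $K$-coinvariants $C_*$ of a projective resolution of $V$ of finite length. This is a bounded complex of projective $k[L/K]$-modules with homology $H_*(K;V)$. Its part in degrees at least $m$ resolves $W=C_m/\partial C_{m+1}$.
\end{proof}

A group has \emph{property FA} if each of its actions on a tree has a fixed point. The module in the next proof is a variant of one used in the theory of Gorenstein dimension \cite{bdt}.

\begin{lemma}\label{lem:ends}
Let $k=\Q$, let $H\leq Q$ be finitely generated, and let $Z$ be a central subgroup of $H$. If $H/Z$ is infinite and has property FA, then $\delta(H/Z)\geq2$.
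\end{lemma}

\begin{proof}
The rank $r$ of $Z$ is finite by Proposition~\ref{prop:add}. Let $q$ be maximal with $E=H_q(N;\Q)\neq0$; this space is finite dimensional. Let $K$ and $L$ be the preimages of $Z$ and $H$ in $G$. Then $H_j(K;E^*)=0$ for $j>r+q$, and
\[
H_{r+q}(K;E^*)\cong H_r(Z;E\otimes E^*).
\]
The trivial module is a summand of $E\otimes E^*$, so this group contains $H_r(Z;\Q)\cong\Q$, on which $H$ acts trivially. By Lemma~\ref{lem:trunc}, the group $H/Z$ has a module $W$ of finite projective dimension with a nonzero invariant vector.

By Stallings' theorem \cite{stallings}, $H/Z$ has one end. Since it is finitely generated, it follows that $H^0(H/Z;P)=H^1(H/Z;P)=0$ for all projective $P$. So a module of projective dimension at most one has no nonzero invariants, and $\pd W\geq2$.
\end{proof}

\section{The hyperelliptic mapping class group}\label{sec:sphere}

Let $S_{0,n}$ be a sphere with $n$ marked points. The Birman--Hilden theorem \cite{bh} identifies $\SMod(S_g)/\langle s\rangle$ with $\Mod(S_{0,2g+2})$. A normal subgroup of $\SMod(S_g)$ has a subgroup of finite index that is torsion free and still normal, and this subgroup embeds in the quotient. So Main Theorem~\ref{thm:smod} is a consequence of the following.

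\begin{theorem}\label{thm:sphere}
For $n\geq5$, every normal subgroup of $\Mod(S_{0,n})$ of type $\FP_\infty$ over a field is finite or has finite index.
\end{theorem}

Let $N$ be such a subgroup, and assume that it is infinite. We may assume that $N$ lies in the pure group $G=\PMod(S_{0,n})$, which is torsion free of dimension $\nu=n-3$. Then $a\geq1$. We will show that $b=0$.

\subsection{Four-holed spheres}
For a multicurve $\mu$, let $A(\mu)$ be the free abelian group generated by its Dehn twists, and let $r(\mu)$ be the rank of $\bar A(\mu)$. By Proposition~\ref{prop:dich}, every pants decomposition has $r(\mu)=b$.

Suppose that $\mu$ has $\nu-1$ components. Its complement contains a unique four-holed sphere $X$, where marked points count as holes. The twists about two curves in $X$ that meet twice generate a free group $F$. Every twist in $X$ lies in $F\times A(\mu)$. We call $X$ \emph{null} or \emph{full} according as case (1) or case (2) of Proposition~\ref{prop:dich} holds. In the null case $N$ meets $[F,F]$ trivially, and in the full case $\bar F\bar A(\mu)$ is virtually abelian. Thus:
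\begin{itemize}
\item[$(*)$] $X$ is full if and only if the twists about some two crossing curves in $X$ have nontrivial powers that commute in $Q$.
\end{itemize}
In particular, the distinction depends only on $X$. The holes of $X$ partition the marked points into four \emph{blocks}. Since $N$ is normal in $\Mod(S_{0,n})$, the distinction depends only on the sizes of the blocks. We may therefore call a partition into four blocks null or full.

A partition into five blocks has ten \emph{mergers}, each obtained by uniting a pair of blocks.

\begin{lemma}\label{lem:five}
Consider a partition into five blocks $B_0,\dots,B_4$.
\begin{enumerate}
\item If the mergers of two disjoint pairs are null, then all ten mergers are null.
\item It is impossible that exactly one of the five mergers of the pairs $\{B_i,B_{i+1}\}$, $i\in\Z/5$, is null.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a multicurve $\mu$ with $\nu-2$ components whose complement contains a five-holed sphere $Y$ with these blocks. A curve $c$ in $Y$ surrounds a pair of blocks. The corresponding merger is null exactly when $r(\mu\cup c)=b-1$.

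(1) Realize the two pairs by disjoint curves $c$ and $d$. Then $r(\mu\cup c)=r(\mu\cup d)=b-1$, while $r(\mu\cup c\cup d)=b$. Hence $r(\mu)=b-2$, and $r(\mu\cup e)\leq b-1$ for every curve $e$ in $Y$.

(2) The five pairs are realized by curves that can be labeled $d_0,\dots,d_4$ so that $d_i$ is disjoint from $d_{i\pm1}$ and crosses $d_{i\pm2}$. Suppose the mergers given by $d_1,\dots,d_4$ are full. For $1\leq i\leq 4$, the group $\bar A(\mu\cup d_i)$ has finite index in both $\bar A(\mu\cup d_{i-1}\cup d_i)$ and $\bar A(\mu\cup d_i\cup d_{i+1})$. So $\bar A(\mu\cup d_0\cup d_1)$ and $\bar A(\mu\cup d_4\cup d_0)$ are commensurable. Hence powers of the twists about $d_1$ and $d_4$ commute in $Q$. By $(*)$, the merger given by $d_0$ is full.
\end{proof}

Since $a\geq1$, the twist group of a pants decomposition contains a nontrivial element of $N$. Deleting a curve that occurs in this element leaves a multicurve with $r=b$. So full partitions exist. Let $n-j$ be the largest size of a block in a full partition. Since $n\geq 5$, we have $3\leq j\leq n-2$.

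\begin{lemma}\label{lem:j}
Every partition into four blocks with a block of size $n-j$ is full, and $j\leq4$.
\end{lemma}

\begin{proof}
Take a full partition with a block $O$ of size $n-j$, and split one of the other blocks in two. The four mergers involving $O$ are null, by the choice of $j$. Not all mergers are null, and any pair avoiding $O$ is disjoint from a pair involving $O$. By Lemma~\ref{lem:five}(1), all mergers avoiding $O$ are full. So we may move a point between two of the three other blocks, keeping them nonempty, and the partition stays full. This proves the first statement.

Suppose $j\geq5$. Take blocks $O,B_1,B_2,B_3,B_4$ of sizes
\[
n-j-1,\quad j-3,\quad 1,\quad 2,\quad 1.
\]
The mergers of $\{O,B_1\}$ and $\{O,B_3\}$ are null by the choice of $j$. The merger of $\{B_4,O\}$ is full by the first statement. By Lemma~\ref{lem:five}(1), the mergers of $\{B_1,B_2\}$, $\{B_2,B_3\}$, and $\{B_3,B_4\}$ are full. This contradicts Lemma~\ref{lem:five}(2).
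\end{proof}

\subsection{Proof of Theorem~\ref{thm:sphere}}
Let $\sigma_1,\dots,\sigma_{n-1}$ be the standard half-twists. Let $t_i$ be the twist about the boundary of the standard disk $D_i$ containing the first $i$ points, so that $t_1=1$ and $t_2=\sigma_1^2$. For $3\leq i\leq n-2$, let $X_i$ be the four-holed sphere $D_i\setminus D_{i-2}$. Its blocks have sizes $i-2$, $1$, $1$, and $n-i$. The lantern relation in $X_i$ reads
\[
t_it_{i-2}=t_{i-1}\cdot(\sigma_{i-1}t_{i-1}\sigma_{i-1}^{-1})\cdot\sigma_{i-1}^2.
\]
All equations below are in $\Mod(S_{0,n})/N$, and $M$ denotes a sufficiently divisible positive integer.

Suppose that $X_i$ is full, with multicurve $\mu$. Then $t_{i-1}^M\in\bar A(\mu)$, so $t_{i-1}^M$ commutes with $\sigma_{i-1}$. It commutes with the other half-twists in any case, and so it is central. The center of $\bar F\bar A(\mu)$ has finite index, so by the transfer $x\mapsto x^M$ is a homomorphism on this group. Applying it to the lantern relation, we conclude:
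\begin{equation}\label{eq:lantern}
\text{if $X_i$ is full, then $t_{i-1}^M$ is central and } t_i^Mt_{i-2}^M=t_{i-1}^{2M}\sigma_{i-1}^{2M}.
\end{equation}

Suppose first that $j=4$. Then $X_4$ is full by Lemma~\ref{lem:j}, so $t_4^M\sigma_1^{2M}=t_3^{2M}\sigma_3^{2M}$ with $t_3^M$ central. Conjugation by the half-twist of $D_4$ fixes $t_4$ and exchanges $\sigma_1$ with $\sigma_3$. This gives $t_4^M\sigma_3^{2M}=t_3^{2M}\sigma_1^{2M}$, and hence $\sigma_1^{4M}=\sigma_3^{4M}$. In particular $\sigma_3^{4M}$ commutes with $\sigma_4^2$. By $(*)$, a partition with three singleton blocks is full, contrary to $j=4$.

So $j=3$, and $X_3$ is full. By \eqref{eq:lantern}, $\sigma_1^{2M}$ is central, and so it equals each of its conjugates $\sigma_i^{2M}$. By $(*)$, every $X_i$ is full. Induction using \eqref{eq:lantern} now gives
\[
t_i^M=\sigma_1^{Mi(i-1)}\qquad(1\leq i\leq n-2).
\]
On the sphere we have $t_{n-2}=\sigma_{n-1}^2$, and $(n-2)(n-3)\neq2$. Therefore $\sigma_1$ has finite order modulo $N$, and so does each $t_i$. The curves $\partial D_2,\dots,\partial D_{n-2}$ form a pants decomposition, so $b=0$. By Proposition~\ref{prop:add}, the subgroup $N$ has finite index. \qed

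\section{Subgroups without twists}\label{sec:notwist}

In this section we prove Theorem~\ref{thm:notwist}. Let $\Mod(S_g)[3]$ be the kernel of the action on $H_1(S_g;\Z/3)$. We need the following known results.

\begin{fact}\label{fact:mod}
Let $g\geq2$, and let $G$ have finite index in $\Mod(S_g)[3]$.
\begin{enumerate}
\item The group $G$ has a finite classifying space. An element of $G$ that preserves a multicurve fixes each component \cite{harer,ivanov}.
\item The curve complex is homotopy equivalent to a wedge of $(2g-2)$-spheres. With $\St$ denoting its reduced homology, $H^i(G;M)\cong H_{4g-5-i}(G;\St\otimes M)$ for every module $M$ \cite{harer}.
\item The Euler characteristic $\chi(G)$ is nonzero \cite{hz}.
\item We have $H_{4g-5}(\Mod(S_g)[3];\Q)\neq0$ \cite{fp}.
\item The stabilizer of a curve is an intersection of subgroups of finite index \cite{lm}.
\end{enumerate}
\end{fact}

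Let $G$ and $N$ be as in Theorem~\ref{thm:notwist}, and suppose that $N$ is infinite. We may assume that $G\leq\Mod(S_g)[3]$. We take $k=\C$, so that $\nu=4g-5$ and $a\geq1$. Set $D=6g-6$.

\subsection{Duality with generic coefficients}
Call a $\C G$-module $M$ \emph{generic} if $\tau-\lambda$ acts bijectively on $M$ whenever $\lambda\in\C$ and $\tau\in G$ is a nontrivial power of a Dehn twist. The dual $M^*$ of a generic module is generic. So is its tensor product with any finite-dimensional module, as one sees by triangularizing $\tau$ on that factor.

\begin{lemma}\label{lem:pd}
If $M$ is generic, then $H_i(G;M)^*\cong H_{D-i}(G;M^*)$.
\end{lemma}

\begin{proof}
The stabilizer of a simplex of the curve complex has a nontrivial power $\tau$ of a Dehn twist in its center. The operator $\tau-1$ on $M$ is invertible and induces zero on the homology of the stabilizer, so this homology vanishes. Hence the equivariant homology of the curve complex with coefficients in $M$ vanishes. Passing to the augmented chain complex and using Fact~\ref{fact:mod}(2), we obtain
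\[
H_i(G;M)\cong H_{i-2g+1}(G;\St\otimes M)\cong H^{D-i}(G;M).
\]
As $G$ has a finite classifying space, the dual of the last group is $H_{D-i}(G;M^*)$.
\end{proof}

Let $\mathcal V$ be the class of $\C Q$-modules that are generic over $G$. For a finite-dimensional $\C G$-module $W$, set
\[
I(W)=\{p: H_p(G;V\otimes W)\neq0\text{ for some }V\in\mathcal V\}.
\]
Lemma~\ref{lem:pd} gives $I(W^*)=\{D-p:p\in I(W)\}$.

\begin{lemma}
The set $I(\C)$ is nonempty.
\end{lemma}

\begin{proof}
We use the algebra $\mathcal U$ of operators affiliated to the von Neumann algebra of $Q$; see \cite[Chapter 8]{luck}. By hypothesis, each $\tau$ as above has infinite order in $Q$. So $\tau-\lambda$ is injective on $\ell^2(Q)$, and hence invertible in $\mathcal U$. Thus $\mathcal U\in\mathcal V$. By additivity of von Neumann dimension,
\[
\sum_p(-1)^p\dim_{\mathcal U}H_p(G;\mathcal U)=\chi(G)\neq0.\qedhere
\]
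\end{proof}

The next proposition says that, in its top degree, $N$ behaves like the fundamental group of a closed aspherical manifold.

\begin{prop}\label{prop:closed}
If $W$ is a finite-dimensional $\C G$-module with $W^N=0$, then $H_a(N;W)=0$ and $H_\nu(G;W)=0$.
\end{prop}

\begin{proof}
Let $\widehat G=\{(x,y)\in G\times G:xN=yN\}$, acting on $W$ through the first coordinate. For $V\in\mathcal V$, the two projections to $G$ give spectral sequences converging to $H_*(\widehat G;V\otimes W)$, with
\begin{align*}
{}'E^2_{pq}&=H_p\bigl(G;V\otimes H_q(N;\C)\otimes W\bigr),\\
{}''E^2_{pq}&=H_p\bigl(G;V\otimes H_q(N;W)\bigr).
\end{align*}
The $\C Q$-modules $H_q(N;\C)$ and $H_q(N;W)$ are finite dimensional. So the first sequence is supported on $p\in I(W)$, and the second on $p\in I(\C)$. Both are supported on $0\leq q\leq a$. Let $t=\max I(\C)$, so that $D-t=\min I(\C)$.

Suppose that $E=H_a(N;W)\neq0$. Choose $V_0\in\mathcal V$ with $H_t(G;V_0)\neq0$, and put $V=V_0\otimes E^*$. Since $V_0$ is a summand of $V\otimes E$, the corner term ${}''E^2_{ta}$ is nonzero. Thus $H_{t+a}(\widehat G;V\otimes W)\neq0$. The first sequence then shows that $I(W)$ contains some $p\geq t$. Hence $I(W^*)$ is nonempty, and its minimum $u$ satisfies $u\leq D-t$.

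Now choose $V\in\mathcal V$ with $H_u(G;V\otimes W^*)\neq0$, and consider the two sequences for $V\otimes W^*$. The corner term ${}'E^2_{u0}$ is nonzero, so $H_u(\widehat G;V\otimes W^*)\neq0$. The second sequence is supported on $p\geq D-t\geq u$, so ${}''E^2_{u0}\neq0$. But $H_0(N;W^*)=(W^N)^*=0$. This contradiction proves that $H_a(N;W)=0$.

Lemma~\ref{lem:trunc}, with $m=a-1$, now gives a $\C Q$-module $W'$ of finite projective dimension with $H_\nu(G;W)\cong H_{b+1}(Q;W')$. This group vanishes by Proposition~\ref{prop:add}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:notwist}}
Let $c$ be a curve cutting off a subsurface of genus one, and let $P$ be its stabilizer in $G$. We claim that $H_\nu(P;\C)\neq0$. By the transfer, it is enough to check this when $G=\Mod(S_g)[3]$. Capping the two sides of $c$ gives an exact sequence
\[
1\to\pi_1(UTS_{g-1})\to P\to\mathrm{SL}_2(\Z)[3]\times\Mod(S_{g-1})[3]\to1,
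\]
where $UT$ denotes the unit tangent bundle \cite[Section 4.2]{fm}. The group $P$ preserves the orientation of this closed $3$-manifold, and $\mathrm{SL}_2(\Z)[3]$ is a nontrivial free group. By Fact~\ref{fact:mod}(4), the corner term of the spectral sequence is nonzero. It lies in degree $3+1+(4g-9)=\nu$, which proves the claim.

Let $\Omega=H^\nu(G;\C G)$. Dualizing a finitely generated projective resolution of length $\nu$ gives a natural isomorphism
\[
H_\nu(G;M)\cong\Hom_G(\Omega,M).
\]
By the claim and Shapiro's lemma, there is a nonzero $G$-map $\phi\colon\Omega\to\C[G/P]$.

Let $P'\geq P$ have finite index in $G$. The module $\C[G/P']$ is semisimple, so it is the direct sum of its $N$-invariants and a module $W$ with $W^N=0$. Proposition~\ref{prop:closed} gives $\Hom_G(\Omega,W)=0$. Thus $N$ acts trivially on the image of $\phi(\Omega)$ in $\C[G/P']$. By Fact~\ref{fact:mod}(5), each nonzero element of $\C[G/P]$ survives in some $\C[G/P']$. So $N$ acts trivially on $\phi(\Omega)$.

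The support of a nonzero element of $\phi(\Omega)$ is then a finite $N$-invariant set of curves in the orbit $G\cdot c$. Since $N$ is normal, every curve in $G\cdot c$ has finite $N$-orbit. But $G\cdot c$ contains a pair of curves that fill $S_g$, namely $c$ and its image under a high power of a pseudo-Anosov element. Such a pair has finite stabilizer. So $N$ is finite, a contradiction. \qed

\section{Subgroups containing a handle}\label{sec:handle}

Throughout this section $k=\Q$ and $G=\Mod(S_g)$, so $\nu=4g-5$. For $1\leq h\leq g-1$, let $\Gamma_h$ be the subgroup supported on a subsurface of genus $h$ with one boundary component. It is well defined up to conjugacy, and $\hd\Gamma_h=4h-2$ by \cite{harer}.

\begin{prop}\label{prop:handle}
Let $g\geq3$, and let $N$ be a normal subgroup of $\Mod(S_g)$ of type $\FP_\infty$ over $\Q$. If $\bar\Gamma_1$ is finite, then $N$ has finite index.
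\end{prop}

\begin{proof}
It suffices to show that $\bar\Gamma_{g-1}$ is finite. Indeed, $G$ contains $\Gamma_{g-1}\times F$, where $F$ is a nonabelian free subgroup of the complementary copy of $\Gamma_1$. This product has homological dimension $\nu$. If its image in $Q$ is finite, then $a=\nu$, and Proposition~\ref{prop:add} applies.

Suppose instead that some $H=\bar\Gamma_h$ is infinite. Take $h$ minimal, so that $2\leq h\leq g-1$. Let $\Gamma'\cong\Gamma_{g-h}$ be the group supported on the complementary subsurface, and let $H'=\bar\Gamma'$. The groups $H$ and $H'$ commute. Thus $Z=H\cap H'$ is central in $HH'$, and
\[
HH'/Z\cong H/Z\times H'/Z.
\]
Let $r$ be the rank of $Z$, which is finite by Proposition~\ref{prop:add}, and let $\alpha=\hd(N\cap\Gamma')$.

We first bound $a$. Inside $\Gamma_h$ there is a copy of $\Gamma_{h-1}\times\Gamma_1$. It has finite image in $Q$ and homological dimension $4h-4$. Together with $\Gamma'$ it generates a direct product, since the complement of the three subsurfaces is a pair of pants \cite[Theorem 3.18]{fm}. Hence
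\begin{equation}\label{eq:a}
a\geq 4h-4+\alpha.
\end{equation}

Next we bound $\delta(H/Z)$. The group $\Gamma_h$ is generated by finitely many twists about nonseparating curves, any two of which meet at most once \cite[Section 4.4]{fm}. As $\bar\Gamma_1$ is finite, any two of these twists generate a finite subgroup of $H$. So $H$ has finite abelianization, and it has property FA by Serre's criterion \cite[I.6.5]{serre}. If $H/Z$ were finite, then $[H,H]$ would be finite by Schur's theorem, and $H$ would be finite. Thus $H/Z$ is infinite, and Lemma~\ref{lem:ends} gives $\delta(H/Z)\geq2$.

Finally, let $K$ be the kernel of $\Gamma'\to H'/Z$. It is an extension of $Z$ by $N\cap\Gamma'$, so $m=\hd K$ is at most $\alpha+r$. Put $j=4(g-h)-2-m$. We claim that $H'/Z$ has a module of finite projective dimension with nonzero homology in degree $j$. If $j=0$, take a free module. If $j>0$, apply Lemma~\ref{lem:trunc} to a $\Gamma'$-module with nonzero homology in degree $4(g-h)-2$.

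Parts (1), (3), and (4) of Lemma~\ref{lem:delta} now give
\[
\delta(Q)\geq r+2+j\geq 4(g-h)-\alpha.
\]
Adding this to \eqref{eq:a} yields $a+\delta(Q)\geq4g-4$, which contradicts Proposition~\ref{prop:add}.
\end{proof}

\section{Passing to the hyperelliptic subgroup}\label{sec:smith}

It remains to show that one of the last two sections always applies. The link is the following form of Smith theory. It is the reason for allowing arbitrary fields in Main Theorem~\ref{thm:smod}.

\begin{lemma}\label{lem:smith}
Let $N$ be a torsion-free normal subgroup of $\Mod(S_g)$ of type $\FP_\infty$. Then $C=N\cap\SMod(S_g)$ is of type $\FP_\infty$ over $\F_2$.
\end{lemma}

\begin{proof}
The group $L=N\rtimes\langle s\rangle$ is of type $\FP_\infty$, and its finite subgroups have order at most two. For such a group, Farrell cohomology with coefficients in an $\F_2L$-module $M$ is the product, via restriction, of the Farrell cohomologies of the normalizers of the subgroups of order two, taken up to conjugacy \cite[Section X.7]{brown}. The normalizer of $\langle s\rangle$ is $C\times\langle s\rangle$. So for $n>4g-5$ the restriction map
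\[
H^n(L;M)\to H^n(C\times\langle s\rangle;M)
\]
is surjective.

By the criterion of Bieri--Eckmann \cite[Theorem 1.3]{bieri}, a group is of type $\FP_\infty$ over $\F_2$ if and only if its cohomology functors take directed systems of modules with zero limit to systems with zero limit. Let $(V_i)$ be such a system of $\F_2C$-modules. Let $s$ act trivially on $V_i$, and let $M_i$ be the induced $L$-module. Then $\varinjlim M_i=0$, so $\varinjlim H^n(L;M_i)=0$.

Over $C\times\langle s\rangle$, the module $V_i$ is a natural summand of $M_i$. For $n>4g-5$, the surjectivity above therefore gives
\[
0=\varinjlim H^n(C\times\langle s\rangle;V_i)\cong\bigoplus_{j=0}^n\varinjlim H^j(C;V_i).
\]
As $n$ is arbitrarily large, $C$ satisfies the criterion.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{thm:mod}]
For $g=2$ we have $\Mod(S_2)=\SMod(S_2)$, and Main Theorem~\ref{thm:smod} applies. Let $g\geq3$, and let $N$ be a normal subgroup of type $\FP_{4g-5}$. After intersecting with $\Mod(S_g)[3]$, we may assume that $N$ is torsion free and of type $\FP_\infty$. By Lemma~\ref{lem:smith} and Main Theorem~\ref{thm:smod}, the group $C=N\cap\SMod(S_g)$ is either trivial or of finite index in $\SMod(S_g)$.

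Suppose that $C$ is trivial. Every simple closed curve lies in the $\Mod(S_g)$-orbit of a curve preserved by $s$, and the twist about such a curve lies in $\SMod(S_g)$. So $N$ contains no nontrivial power of a Dehn twist. By Theorem~\ref{thm:notwist}, it is finite.

Suppose that $C$ has finite index. Two curves that are preserved by $s$ and meet once give twists generating a copy of $\Gamma_1$ in $\SMod(S_g)$. So $\bar\Gamma_1$ is finite, and $N$ has finite index by Proposition~\ref{prop:handle}.
\end{proof}

\p{Application to free groups.} We finish by proving Theorem~\ref{thm:out}. Take $k=\Q$ and $G=\Out(F_n)$. Then $\nu=2n-3$ by \cite{cv}, and $G$ has property FA by \cite{cv2}. Let $N$ be an infinite normal subgroup of type $\FP_\infty$ over $\Q$. Since $G$ is virtually torsion free, $a\geq1$.

Let $x_1,\dots,x_n$ be a basis of $F_n$. The automorphism $\tau$ that sends $x_2$ to $x_2x_1$ and fixes the other basis elements is the identity on $\langle x_1,x_2x_1x_2^{-1}\rangle$. Multiply a single $x_i$ with $i\geq3$, on the left or on the right, by the elements of this subgroup. This gives $2n-4$ mutually conjugate free subgroups $E_l$ of rank two, and
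\[
\langle\tau\rangle\times E_1\times\dots\times E_{2n-4}\leq G.
\]
Each $E_l$ contains a conjugate $\tau_l$ of $\tau$, namely multiplication by $x_1$. By Proposition~\ref{prop:dich}, the group $\langle\tau,\tau_1,\dots,\tau_{2n-4}\rangle\cong\Z^\nu$ contains a nontrivial element of $N$.

If this element is a power of $\tau$, then $N$ meets $E_1$ nontrivially. Otherwise it involves some $\tau_l$, and then case (2) of Proposition~\ref{prop:dich} holds for $E_l$ and the remaining $\nu-1$ generators. Either way $N$ meets one of the $E_l$, and hence all of them, nontrivially. So $a\geq2n-4$, and $\delta(Q)\leq1$ by Proposition~\ref{prop:add}. Since $Q$ has property FA, Lemma~\ref{lem:ends} with $Z=1$ shows that $Q$ is finite. \qed

\end{document}
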